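\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Area}{\mathrm{Area}}

\begin{document}

\title[Tangent cones in dimension three]{Tangent cones and asymptotic cones of collapsed three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct one complete metric with non-negative Ricci curvature on $\R^3$, whose asymptotic cones include every non-negatively curved Alexandrov half-plane, based at any boundary point. The same spaces are tangent cones at one point of a limit of closed $3$-manifolds with non-negative Ricci curvature. Hence non-polar limit spaces exist in dimension three, the lowest possible dimension. For convex subsets of the plane based at a non-interior point, we also determine all possible limit measures.
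\end{abstract}

\maketitle

\section{Introduction}

The structure theory of spaces with a lower curvature bound rests on their tangent cones. Under a lower bound of the sectional curvature, each tangent cone is a metric cone with the base point as its vertex, see \cite{BBI}. Cheeger and Colding \cite{CC-Ann, CC} proved the same under a lower bound of the Ricci curvature, provided that the volume does not collapse. These cones need not be unique \cite{Perelman, CC}, and Colding and Naber \cite{CN} described which families of smooth cross sections can occur.

In the collapsed case tangent cones need not be metric cones, and Cheeger and Colding \cite{CC} proposed a weaker property. A point $y$ of a length space $Y$ is a \textbf{pole} if every point of $Y$ lies on a ray from $y$. A limit space is \textbf{polar} if the base points of all its iterated tangent cones are poles. They proved that polar limit spaces have integral Hausdorff dimension, and left open whether all limit spaces are polar. Menguy \cite{Menguy} found non-polar examples, and Pan and Wei \cite{PW} later found examples of non-integral Hausdorff dimension.

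Both constructions take place in higher dimensions. In dimension two the Ricci curvature is the sectional curvature, so no such example exists. In dimension three the condition $Rc\geq 0$ is topologically rigid \cite{SY, Liu}, while recent examples with large integral of scalar curvature show that it is metrically more flexible than $\sec\geq 0$ (see the account in \cite[Section 1]{CLL}). To our knowledge, the following has remained open.

\begin{question}\label{ques}
Is every limit of $3$-manifolds with a lower Ricci bound polar? Which spaces occur as tangent cones of such limits, or as asymptotic cones of $3$-manifolds with $Rc\geq 0$?
\end{question}

All limits below are pointed measured Gromov-Hausdorff limits, and measures are considered up to a positive constant factor. We write $\lambda X$ for the space $X$ with distances multiplied by $\lambda$. An \textbf{asymptotic cone} of $(X,x)$ is a limit of $(\lambda_j^{-1}X,x)$ with $\lambda_j\to\infty$, and a \textbf{tangent cone} at $x$ is such a limit with $\lambda_j\to 0$.

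Our main result answers the first part of Question \ref{ques} negatively. It shows moreover that the cones form an infinite-dimensional family of spaces, which need not resemble metric cones at all.

\begin{theorem}\label{thm main}
There exist a complete smooth metric $g$ on $\R^3$ with $Rc\geq 0$, and a compact limit $(X,x)$ of smooth metrics on $S^3$ with $Rc\geq 0$, such that each of the following is both an asymptotic cone of $(\R^3,g)$ and a tangent cone of $X$ at $x$.
\begin{enumerate}
\item[(a)] The space $(Y,y)$, with some limit measure, where $Y$ is any complete Alexandrov surface of non-negative curvature homeomorphic to the closed half-plane, and $y$ is any point of $\partial Y$.
\item[(b)] The space $(C,c,u^{3-k}\mathcal{H}^k)$, where $C\subset\R^2$ is any closed unbounded convex set of dimension $k\in\{1,2\}$, the point $c\in C$ is not an interior point of $C$ in $\R^2$, and $u\geq 0$ is any non-zero concave function on $C$.
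\end{enumerate}
\end{theorem}

For example, $([-1,\infty),0)$ occurs, and its base point is not a pole. The region $\{\xi_2\geq \xi_1^2\}\subset\R^2$ occurs, and it has no pole at all. Taking products with small spheres, we get the exact range of dimensions.

\begin{cor}\label{cor polar}
Non-polar limits of $n$-manifolds with a uniform lower Ricci bound exist if and only if $n\geq 3$.
\end{cor}

The list of measures in (b) is complete. In particular, the second part of Question \ref{ques} is settled for one-dimensional cones.

\begin{cor}\label{cor class}
Let $(C,c)$ be as in Theorem \ref{thm main} (b). Then $(C,c,\nu)$ is an asymptotic cone of a complete $3$-manifold with $Rc\geq 0$ if and only if $\nu=u^{3-k}\mathcal{H}^k$ for a non-zero concave $u\geq 0$. The same holds for tangent cones of limits of $3$-manifolds with a lower Ricci bound. In both settings, every cone of Hausdorff dimension one is of this form.
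\end{cor}

We make no claim about two-dimensional cones based at an interior point.

All our metrics are invariant under $O(2)$. We approximate each space in Theorem \ref{thm main} by the orbit space of a convex hypersurface in $\R^4$, which has one conical point and one conical end. We then shorten the orbits without changing the orbit space, until the end of one hypersurface can be glued into the conical point of another. The neck used for this gluing is a rotationally symmetric version of the slowly varying cones of \cite{Perelman, CC, CN}. The idea of assembling one example from infinitely many models at separated scales also goes back to these papers and to \cite{Menguy}.

\section{Rotational metrics and their deformations}

We fix a distance $\mathbf{d}$ which induces the convergence of pointed, proper metric measure spaces, the measures being normalized by $\int(1-d(x,\cdot))_+\,d\nu=1$. Rescaling by a fixed factor is continuous with respect to $\mathbf{d}$.

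A smooth Riemannian $3$-manifold is \textbf{rotational} if $O(2)$ acts on it isometrically, and near each orbit the action is equivalent to the standard one on $\R\times\R^2$. The fixed point set is the \textbf{axis}. The orbit space $(B,g_B)$ is a surface whose boundary is the axis, and away from the axis we have locally
\begin{align}
g=g_B+w^2d\theta^2, \nonumber
\end{align}
where $2\pi w$ is the length of the orbit. Let $K$ be the Gaussian curvature of $g_B$. The mixed components of the Ricci tensor vanish, and the others are
\begin{align}
Rc\big|_{TB}=Kg_B-\frac{\nabla^2w}{w},\qquad Rc\Big(\frac{\partial_\theta}{w},\frac{\partial_\theta}{w}\Big)=-\frac{\Delta w}{w}. \label{eq Ricci}
\end{align}
If $e$ is a unit vector tangent to the axis, all planes containing $e$ have sectional curvature $K$. Hence
\begin{align}
Rc(e,e)=2K\qquad\text{on the axis}. \label{eq axis}
\end{align}

We call $(B,g_B,w\,dA)$ the \textbf{base}. The projection to $B$ sends the volume to $2\pi w\,dA$, and changes the distance between two points $p,q$ by at most $\pi w(q)$. Therefore, if $w\to0$ uniformly on balls of each fixed radius along a sequence of complete rotational spaces, then the spaces and their bases have the same limits.

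A rotational metric is \textbf{admissible} if $Rc\geq 0$, and there is a compact invariant set $Z$, possibly empty, such that
\begin{align}
Rc>0\ \text{ on } Z,\qquad K\geq 0\ \text{ outside } Z. \nonumber
\end{align}
Every rotational metric with $\sec\geq 0$ is admissible.

A \textbf{link} is a smooth rotationally symmetric metric $h$ on $S^2$ with Gaussian curvature $K_h>1$. The cone $C(h)=dr^2+r^2h$ has $\sec\geq 0$. Its base is a flat sector, whose angle is less than $\pi$ by the Bonnet-Myers Theorem. We allow a complete rotational space to have one singular point, called its \textbf{vertex}, near which it is equivariantly isometric to a neighborhood of the tip of some $C(h)$. In this case the vertex is the base point, and admissibility refers to the smooth part. We say that a space has a \textbf{conical end} with link $h$ if, outside a compact set, it is equivariantly isometric to $\{r>r_0\}\subset C(h)$.

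A \textbf{profile} is a smooth, concave, increasing function $F:[0,\infty)\to[0,\infty)$, such that $F(t)=t$ near $0$ and $F'$ is a positive constant near $\infty$. Compositions of profiles are profiles, and so is $F_\delta(t)=\delta F(t/\delta)$ for $\delta>0$. Note that $F(t)\leq t$.

\begin{lemma}\label{lem profile}
Let $g_B+w^2d\theta^2$ be admissible and let $F$ be a profile. Let $\rho$ be a positive continuous function on $B$ (with the vertex removed, if there is one), which is smooth with $\nabla^2\rho\leq 0$ away from the axis. Put
\begin{align}
w_\delta=\rho\, F_\delta(w/\rho). \nonumber
\end{align}
Then $g_B+w_\delta^2d\theta^2$ is admissible for all small $\delta>0$.
\end{lemma}

\begin{proof}
Near each smooth point of the axis we have $w_\delta=w$, so the metric is unchanged there. Elsewhere put $t=w/\rho$. The function $(a,b)\mapsto bF_\delta(a/b)$ is concave for $a,b>0$, and its partial derivatives at $(w,\rho)$ are $F_\delta'(t)>0$ and $F_\delta(t)-tF_\delta'(t)\geq 0$. From $\nabla^2\rho\leq 0$, we get
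\begin{align}
\frac{\nabla^2w_\delta}{w_\delta}\leq\mu\,\frac{\nabla^2w}{w},\qquad\text{where}\quad \mu=\frac{tF_\delta'(t)}{F_\delta(t)}\in(0,1]. \nonumber
\end{align}
Let $Rc_\delta$ be the new Ricci tensor. By (\ref{eq Ricci}),
\begin{align}
Rc_\delta\big|_{TB}\geq(1-\mu)Kg_B+\mu\, Rc\big|_{TB},\qquad -\frac{\Delta w_\delta}{w_\delta}\geq-\mu\,\frac{\Delta w}{w}. \label{eq new Ricci}
\end{align}
Thus at the points where $K\geq 0$, we have $Rc_\delta\geq 0$, with strict inequality on $Z$.

It remains to consider the compact set $Z\cap\{K\leq 0\}$. By (\ref{eq axis}) it does not meet the axis, so $t$ has a positive lower bound on it. Since $F$ is affine with positive slope near $\infty$, we have $\mu\to1$ uniformly on this set as $\delta\to 0$. Then (\ref{eq new Ricci}) gives $Rc_\delta>0$ there for small $\delta$.
\end{proof}

\begin{cor}\label{cor shrink}
Let $N$ be a complete admissible space with vertex $o$, and let $a,R>0$. Then there is a complete admissible space $N'$ with a vertex, having the same $(B,g_B)$ and a new warping function $w'$, such that:
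\begin{enumerate}
\item the link at the vertex has area less than $a$, and $w'\leq a$ on $B_R(o)$;
\item outside a compact set, $w'=G(w)$ for some profile $G$;
\item the base of $N'$ is as close as we wish to the base of $N$.
\end{enumerate}
\end{cor}

\begin{proof}
Near $o$ the base is a flat sector of angle less than $\pi$, so there is a linear function $\ell$ on the sector which is positive away from $o$. Choose $r_0>0$ such that $\{\ell\leq 3r_0\}$ lies in the conical region. Let $\chi$ be smooth and concave, with $\chi(t)=t$ for $t\leq r_0$ and $\chi$ constant for $t\geq 2r_0$. Let $\rho=\chi(\ell)$, extended to $B$ by this constant.

Take a profile $F$ with slope $\epsilon$ near $\infty$, and apply Lemma \ref{lem profile}. Then (2) holds. Near $o$ the function $w_\delta$ is homogeneous of degree one, so the new metric is a cone over a smooth metric $h'$. On a cone, the vertical Ricci curvature is $(K_{h'}-1)/r^2$. Hence the second inequality of (\ref{eq new Ricci}) gives $K_{h'}>1$, and $h'$ is a link.

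Finally $\epsilon t\leq F(t)\leq\epsilon t+C_F$ for a constant $C_F$, which implies
\begin{align}
\epsilon w\leq w_\delta\leq\epsilon w+C_F\,\delta\rho. \nonumber
\end{align}
Choosing first $\epsilon$ and then $\delta$ small, we get (1). For fixed $\epsilon$, we have $w_\delta/\epsilon\to w$ uniformly as $\delta\to0$, which gives (3).
\end{proof}

The next lemma is the analogue of the slow variation lemma of \cite{CN}. We include the proof, because we need the resulting metric to be admissible and exactly conical at both ends.

\begin{lemma}\label{lem neck}
Let $h_-,h_+$ be links with $\Area(h_+)<\Area(h_-)$. Then there is an admissible space, homeomorphic to $\R^3$, which has a vertex with link $h_-$ and a conical end with link $h_+$.
\end{lemma}

\begin{proof}
Define $c\in(0,1)$ and $a>0$ by $c^2\Area(h_-)=\Area(h_+)=4\pi a$. Using the enclosed area as a coordinate, the smooth rotationally symmetric metrics of area $4\pi a$ on $S^2$ are exactly
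\begin{align}
\frac{dz^2}{\varphi(z)}+\varphi(z)\,d\theta^2,\qquad z\in[-a,a], \nonumber
\end{align}
where $\varphi$ is smooth, positive on $(-a,a)$, and satisfies $\varphi(\pm a)=0$, $\varphi'(\pm a)=\mp2$. The Gaussian curvature is $-\varphi''/2$ and the area form is $dz\wedge d\theta$.

Interpolating $\varphi$ linearly, we get links $h_s$, $0\leq s\leq 1$, with $h_0=c^2h_-$ and $h_1=h_+$, which all have the same area form. So $E=\frac12h_s^{-1}\partial_sh_s$ is trace free. Choose $\eta,\kappa>0$ with
\begin{align}
1+\eta<c^{-1},\qquad K_{h_s}\geq(1+\eta)^2+\kappa\quad\text{for all } s. \nonumber
\end{align}

For large $L$, let $f$ be a smooth concave function with $f(0)=0$ and
\begin{align}
f'=c^{-1}\ \text{ on }[0,1],\qquad f'=1+\eta-\frac{\eta\log r}{3L}\ \text{ on }[e^L,e^{2L}],\qquad f'=1\ \text{ on }[e^{3L},\infty). \nonumber
\end{align}
Then $r\leq f\leq r/c$. Fix a smooth function $\sigma:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
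\begin{align}
s(r)=\sigma\Big(\frac{\log r}{L}\Big),\qquad g=dr^2+f(r)^2h_{s(r)},\qquad Z=\{e^L\leq r\leq e^{2L}\}. \nonumber
\end{align}
This metric is $C(h_-)$ for $r\leq 1$. For $r\geq e^{3L}$ it is $C(h_+)$, after a translation of $r$.

Outside $Z$ the function $s$ is locally constant, $f''\leq0$ and $(f')^2\leq K_{h_s}$. Hence $\sec\geq 0$ there, and in particular $K\geq 0$.

On $Z$, the level sets of $r$ have shape operator $A=\frac{f'}{f}I+s'E$. Let $V$ be a unit vector tangent to a level set. From the Riccati, Codazzi and Gauss equations,
\begin{align}
Rc(\partial_r,\partial_r)&=-\frac{2f''}{f}-(s')^2|E|^2, \nonumber\\
Rc(\partial_r,V)&=s'\,(\mathrm{div}_{h_s}E)(V), \nonumber\\
Rc(V,V)&=\frac{K_{h_s}-(f')^2}{f^2}-\frac{f''}{f}-\Big\langle\Big(s''E+(s')^2\partial_sE+\frac{2f's'}{f}E\Big)V,V\Big\rangle. \nonumber
\end{align}
On $Z$ we have $f''=-\frac{\eta}{3Lr}$ and $r|s'|+r^2|s''|\leq \frac{C}{L}$, where $C$ denotes constants independent of $L$. Therefore
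\begin{align}
r^2Rc(\partial_r,\partial_r)\geq\frac{2c\eta}{3L}-\frac{C}{L^2},\qquad r^2|Rc(\partial_r,V)|\leq\frac{C}{L},\qquad r^2Rc(V,V)\geq c^2\kappa-\frac{C}{L}. \nonumber
\end{align}
The product of the two lower bounds has order $L^{-1}$, while the square of the mixed term is $O(L^{-2})$. Hence $Rc>0$ on $Z$ for large $L$.
\end{proof}

\begin{prop}\label{prop glue}
Let $N$ be a complete admissible space whose vertex has link $h_+$. Let $(P,p)$ be a complete admissible space with a conical end of link $h_-$, where $\Area(h_+)<\Area(h_-)$. Given $R>0$, there is a compact space $Q$, which is the union of a compact domain of $P$ containing $B_R(p)$ and an annulus $S^2\times[0,1]$, with the following property.

For small $\tau>0$, replacing a ball of radius $O(\tau)$ around the vertex of $N$ by $\tau Q$ gives a complete admissible space $N\#_\tau P$. As $\tau\to0$, the base of $(N\#_\tau P,p)$ converges to the base of $N$.
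\end{prop}

\begin{proof}
Cut $P$ along a sphere $\{r=r_1\}$ in its conical end, outside $B_R(p)$. Enlarge the space given by Lemma \ref{lem neck} until it coincides with $C(h_-)$ for $r\leq 2r_1$, and attach its part $\{r\geq r_1\}$ to the compact part of $P$. The result is the union of a compact set $Q$ and $\{r\geq r_2\}\subset C(h_+)$, and we may assume that it is conical near $\partial Q$.

For small $\tau$, the ball of radius $2\tau r_2$ around the vertex of $N$ is conical. Replace the ball of radius $\tau r_2$ by $\tau Q$. In both gluings the metrics agree on a neighborhood of the gluing sphere, so the result is admissible.

The removed piece and the inserted piece both have diameter $O(\tau)$ and volume $O(\tau^3)$. A shortest path in either space can be modified, between its first and last visit to that piece, into a path in the other space at a cost $O(\tau)$. So distances change by $O(\tau)$, in the spaces and in their bases. The convergence follows.
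\end{proof}

\section{Convex hypersurfaces and their bases}

A \textbf{block} is a complete convex hypersurface in $\R^2\times\R^2$, homeomorphic to $\R^3$ and invariant under the action of $O(2)$ on the second factor, which is smooth except for one vertex and has a conical end with a round link. Blocks have $\sec\geq 0$, so they are admissible.

Let $\mathcal{B}$ be the closure of the set of bases of blocks. Every round link is the link of the conical end of a smooth rotationally symmetric metric on $\R^3$ with $\sec\geq0$. Hence by Corollary \ref{cor shrink} and Proposition \ref{prop glue}, the base of a block is a limit of smooth complete $3$-manifolds with $Rc\geq0$. By Gromov's Compactness Theorem, $\mathcal{B}$ is compact.

Let $D\subset\R^2\times\R$ be a closed convex set, with coordinates $(\xi,t)$, which is symmetric under $t\mapsto-t$. Its \textbf{cap} is $\partial D\cap\{t\geq0\}$, with the intrinsic metric. Its \textbf{equator} is $\partial D\cap\{t=0\}$. If $D$ is two-dimensional, $\partial D$ is understood as the doubly covered set $D$, and the cap is the quotient of $\partial D$ by the reflection.

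We use the classical fact that local Hausdorff convergence of convex sets, with a limit of dimension at least two, implies convergence of the intrinsic metrics and of the area measures of their boundaries. See \cite{Alexandrov} and \cite[Section 10.2]{BBI}.

\begin{lemma}\label{lem cap}
Assume that $D$ has non-empty interior, $0\in\partial D$, and $D\cap\{t=0\}$ is unbounded. Then the cap of $D$, with base point $0$ and measure $t\,dA$, belongs to $\mathcal{B}$.
\end{lemma}

\begin{proof}
The set $D$ contains a ray from $0$ with unit direction $v\in\R^2$. By symmetry, there is a unit vector $e\in\R^2$ with $\langle\xi,e\rangle\geq0$ on $D$. We can also write
\begin{align}
D=\bigcap_{i\geq 1}\{c_i|t|\leq\ell_i(\xi)\}, \nonumber
\end{align}
where $c_i\geq0$ and $\ell_i$ is affine. Note that $\langle v,e\rangle\geq0$, that $\ell_i(0)\geq0$, and that $\ell_i$ is non-decreasing in the direction $v$.

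For $z=(\xi,\zeta)\in\R^2\times\R^2$ and $\eta,\eta',\Lambda>0$, define the convex, $O(2)$-invariant functions
\begin{align}
f_0(z)&=\eta|z|-\langle z,e+2\eta v\rangle, \nonumber\\
f_i(z)&=c_i\sqrt{|\zeta|^2+\eta^2}-\ell_i(\xi)-\eta\langle z,v\rangle-(c_i+1)\eta,\qquad 1\leq i\leq m, \nonumber\\
f_\infty(z)&=|z+\Lambda v|-(1+\eta')\langle z+\Lambda v,v\rangle. \nonumber
\end{align}
The functions $f_0,\dots,f_m$ are Lipschitz, and their asymptotic slopes in the direction $v$ are at most $-\eta$. So we can fix $\eta'$ such that, for every $\Lambda$, they all tend to $-\infty$ as $z\to\infty$ in $\{f_\infty\leq1\}$. We then take $\Lambda$ large, and note that $f_\infty\to-\infty$ on bounded sets as $\Lambda\to\infty$.

Let $f$ be the regularized maximum of $f_0,\dots,f_m,f_\infty$ with a small parameter $\kappa$, see \cite[Lemma I.5.18]{Demailly}. It is a smooth, convex, non-decreasing function of these arguments. It lies between their maximum and their maximum plus $\kappa$, and it equals any argument which exceeds all the others by $2\kappa$. Thus $f$ is convex, and smooth away from $0$ and $-\Lambda v$.

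Choose $m$ large, then $\eta$ small, then $\eta'$ and $\Lambda$ as above, and finally $\kappa$ small. Since $D$ has interior points, $f$ takes negative values, and $\{f\leq0\}$ is as close as we wish to $\{(\xi,\zeta):(\xi,|\zeta|)\in D\}$ on any given ball.

Let $N=\{f=0\}$. Since $f_0(-\Lambda v)>0$, this convex hypersurface is smooth away from $0$. We have $f_0(0)=0$ while the other functions are negative at $0$, so near $0$ it is the circular cone $\{f_0=0\}$. By the choice of $\eta'$, outside a compact set it is the circular cone $\{f_\infty=0\}$. It is a graph over $v^\perp$, because $v$ is interior to the recession cone of $\{f\leq0\}$.

So $N$ is a block. Its base is the cap of $\{f\leq0\}\cap\{\zeta_2=0\}$, with $w=\zeta_1$. The conclusion follows by letting the approximation improve.
\end{proof}

\begin{prop}\label{prop models}
The spaces in Theorem \ref{thm main} (b) belong to $\mathcal{B}$. Each space in Theorem \ref{thm main} (a) belongs to $\mathcal{B}$ with a suitable measure.
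\end{prop}

\begin{proof}
We first treat (b). We may assume that $c=0$ and that $u$ is upper semicontinuous. If $k=2$, Lemma \ref{lem cap} applies to
\begin{align}
D_\epsilon=\{(\xi,t):\ \xi\in C,\ |t|\leq\epsilon u(\xi)\}. \nonumber
\end{align}
As $\epsilon\to0$, the caps converge to $C$. Over compact subsets of the interior of $C$, the measures $\epsilon^{-1}t\,dA$ converge to $u\,\mathcal{H}^2$. Within a fixed ball $u$ is bounded, and the part of the cap lying over a thin neighborhood of $\partial C$ has small area when $\epsilon$ is small. So the limit measure is $u\,\mathcal{H}^2$.

If $k=1$, regard $C$ as an interval in $\R$. Apply the case $k=2$ to the set
\begin{align}
\{(\xi_1,\xi_2):\ \xi_1\in C,\ 0\leq\xi_2\leq\epsilon u(\xi_1)\}, \nonumber
\end{align}
with the boundary point $0$ and the concave density $u(\xi_1)$. As $\epsilon\to0$, these spaces converge to $(C,0,u^2\mathcal{H}^1)$.

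Now we treat (a). Since $\mathcal{B}$ is compact, it suffices to approximate $(Y,y)$ as a pointed metric space by caps as in Lemma \ref{lem cap}.

Let $b$ be the supremum of the Busemann functions of the rays from $y$. By the Cheeger-Gromoll construction (see \cite[Section 10.5]{BBI} for Busemann functions on Alexandrov spaces), $Y_j=\{b\leq j\}$ is a compact convex set containing $B_j(y)$. From every point there is a ray along which $b$ increases with unit speed, so $Y\setminus Y_j$ has no bounded component. Hence $Y_j$ is a disc. It has non-negative curvature, and its boundary passes through $y$ and has length at least $j$.

Alexandrov's theorem on convex caps \cite{Alexandrov, Pogorelov} states that every compact Alexandrov disc of non-negative curvature is isometric to the cap of a compact symmetric convex set, of dimension two or three, with its boundary corresponding to the equator. We apply it to $Y_j$, and replace the convex set by a sufficiently small neighborhood of it.

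This gives symmetric convex bodies $D_j$ with non-empty interior and with $0$ on the equator, whose caps converge to $(Y,y)$. Their equators are convex plane curves of length tending to $\infty$. Let $q_j$ be a point of the equator farthest from $0$. Then $|q_j|\to\infty$, and by symmetry $\langle z,q_j\rangle\leq|q_j|^2$ on $D_j$.

Consider the projective map
\begin{align}
\Pi_j(z)=\frac{z}{1-\langle z,q_j\rangle/|q_j|^2}. \nonumber
\end{align}
It sends $D_j\cap\{\langle z,q_j\rangle<|q_j|^2\}$ onto a closed symmetric convex set $D_j'$, and the segment $[0,q_j)$ onto a ray. So Lemma \ref{lem cap} applies to $D_j'$. On each fixed ball, $\Pi_j$ converges to the identity in $C^1$. Hence the caps of $D_j'$ also converge to $(Y,y)$.
\end{proof}

\section{Realization of the cones by gluing}

Since $\mathcal{B}$ is compact, we can fix a sequence of blocks $N_j$, with bases $B_j$, such that every element of $\mathcal{B}$ is the limit of a subsequence of $B_j$. We will place these blocks at increasing scales to get asymptotic cones, and at decreasing scales to get tangent cones.

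By the Schoenflies Theorem, the part of a block between a small sphere around its vertex and a large sphere in its end is diffeomorphic to $S^2\times[0,1]$. So each gluing below only adds annuli.

\begin{prop}\label{prop infinity}
There is a complete smooth metric on $\R^3$ with $Rc\geq0$, for which every element of $\mathcal{B}$ is an asymptotic cone.
\end{prop}

\begin{proof}
For a link $h$ and a profile $F$, let $C(h,F)$ be the metric obtained from $C(h)$ by replacing its warping function $w$ with $F(w)$. We construct smooth complete rotational metrics $(M_j,p)$ on $\R^3$ with $Rc\geq0$, and scales $\lambda_j\geq j$, such that for $j\geq1$:
\begin{enumerate}
\item outside a compact set, $M_j$ is equivariantly isometric to $\{r>r_j\}\subset C(h_j,F_j)$, for some link $h_j$ and profile $F_j$;
\item the base of $\lambda_j^{-1}M_j$ is within $\mathbf{d}$-distance $1/j$ of $B_j$, and the warping function of $\lambda_j^{-1}M_j$ is at most $1/j$ on the ball of radius $j$ around $p$;
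\item $M_j$ agrees with $M_{j-1}$ on the ball of radius $3j\lambda_{j-1}$ around $p$.
\end{enumerate}
Let $M_0$ be a smooth rotationally symmetric metric with $\sec\geq0$ and a conical end. Take $F_0(t)=t$ and $\lambda_0=1$, so that (1) holds for $j=0$.

Assume that $M_{j-1}$ is given, and write $h=h_{j-1}$, $F=F_{j-1}$. Apply Corollary \ref{cor shrink} to $N_j$, with $R=j+1$ and $a<\min\{1/j,\Area(h)\}$, to get $N_j'$. By Proposition \ref{prop glue}, we can form
\begin{align}
P=N_j'\,\#_\tau\, C(h). \nonumber
\end{align}
This is an admissible space whose vertex has link $h$. We may assume that its base is within $\frac{1}{2j}$ of $B_j$, and that its warping function $w$ is at most $1/j$ on the ball of radius $j+\frac12$. Write its metric as $g_B+w^2d\theta^2$, and consider
\begin{align}
\lambda^2g_B+F(\lambda w)^2d\theta^2=\lambda^2\big(g_B+F_{1/\lambda}(w)^2d\theta^2\big). \label{eq outer}
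\end{align}
By Lemma \ref{lem profile} with $\rho=1$, this metric has $Rc\geq0$ for large $\lambda$.

There is $r_*>0$, independent of $\lambda$, such that (\ref{eq outer}) coincides with $C(h,F)$ on the ball of radius $r_*\lambda$ around the vertex. So for large $\lambda$, we can replace its part $\{r\leq 2r_{j-1}\}$ by the compact part of $M_{j-1}$ bounded by $\{r=2r_{j-1}\}$. This defines a smooth complete metric $M_j$ with $Rc\geq 0$.

Property (1) follows from Corollary \ref{cor shrink} (2), since profiles are closed under composition and rescaling. The replaced pieces do not depend on $\lambda$, and
\begin{align}
F_{1/\lambda}(w)\leq w,\qquad F_{1/\lambda}(w)\to F'(\infty)\,w\quad\text{uniformly as }\lambda\to\infty. \nonumber
\end{align}
Hence the base of $\lambda^{-1}M_j$ converges to the base of $P$. So (2) and (3) hold once $\lambda_j=\lambda>\lambda_{j-1}$ is large enough.

By (3), the metrics $M_j$ stabilize on larger and larger balls. They define a complete smooth manifold $M$ with $Rc\geq0$. It is the union of a ball and a chain of annuli, so it is diffeomorphic to $\R^3$. It agrees with $M_j$ on the ball of radius $3j\lambda_j$. By (2), whenever a subsequence of $B_j$ converges, the corresponding subsequence of $(\lambda_j^{-1}M,p)$ has the same limit.
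\end{proof}

\begin{prop}\label{prop point}
There is a compact limit $(X,x)$ of smooth metrics on $S^3$ with $Rc\geq0$, such that every element of $\mathcal{B}$ is a tangent cone of $X$ at $x$.
\end{prop}

\begin{proof}
We construct compact admissible spaces $X_j$ with a vertex, homeomorphic to $S^3$, and scales $\lambda_j$. Denote the base of $X_j$ by $A_j$. Let $X_0$ be a closed convex hypersurface of revolution with one vertex, and let $\lambda_0=1$.

Assume that $X_{j-1}$ is given, and let $h$ be the round link of the end of $N_j$. By Corollary \ref{cor shrink}, we deform $X_{j-1}$ to a space $X_{j-1}'$, whose warping function is at most $1/j$ everywhere and whose link has area less than $\Area(h)$. Apply Proposition \ref{prop glue} with $R=3j$, and put
\begin{align}
X_j=X_{j-1}'\,\#_{\lambda_j}N_j. \nonumber
\end{align}
Both steps change the base as little as we wish. So we may assume that $\lambda_j\leq\lambda_{j-1}/2$, that $\mathrm{diam}\,A_j\leq\mathrm{diam}\,A_{j-1}+2^{-j}$, and that
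\begin{align}
\mathbf{d}\big(\lambda_i^{-1}A_j,\ \lambda_i^{-1}A_{j-1}\big)<2^{-j}\qquad\text{for all } 0\leq i<j. \label{eq Cauchy}
\end{align}

In place of $N_j$, we can also glue into $X_{j-1}'$ a smooth rotationally symmetric $\R^3$ with $\sec\geq0$, whose conical end has link $h$. At a small enough scale, this gives a smooth metric $M_j$ on $S^3$ with $Rc\geq0$. Its warping function is at most $1/j$, its base is within $2^{-j}$ of $A_{j-1}$, and its diameter is bounded independently of $j$.

A subsequence of $M_j$ converges to a compact space $(X,x)$. Since the warping functions tend to zero, $A_{j-1}$ has the same limit along this subsequence. Summing (\ref{eq Cauchy}) over $j>i$, we get
\begin{align}
\mathbf{d}\big(\lambda_i^{-1}X,\ \lambda_i^{-1}A_i\big)\leq2^{-i}. \nonumber
\end{align}
The space $\lambda_i^{-1}A_i$ agrees with $B_i$ on the ball of radius $3i$ around the vertex. Hence $(\lambda_i^{-1}X,x)$ and $B_i$ have the same subsequential limits.
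\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Combine Propositions \ref{prop models}, \ref{prop infinity} and \ref{prop point}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor polar}]
The space $X$ has $([-1,\infty),0)$ as a tangent cone, so it is not polar. For $n>3$, it is also the limit of $M_j\times j^{-1}S^{n-3}$. For $n\leq2$, the limits are Alexandrov spaces, whose iterated tangent cones are metric cones.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor class}]
Theorem \ref{thm main} gives the sufficiency. Conversely, in both settings the cone is a limit of $3$-manifolds with $Rc\geq-\epsilon_j$, where $\epsilon_j\to0$. By the stability of the curvature-dimension condition \cite{LV, Sturm}, it satisfies $CD(0,3)$. So $\nu$ has full support in $C$ and satisfies the Brunn-Minkowski inequality with exponent $\frac13$.

By Borell's theorem \cite{Borell}, such a measure on a $k$-dimensional convex set has a density with respect to $\mathcal{H}^k$, whose $\frac{1}{3-k}$-th power is concave. This gives the necessity.

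Finally, Honda \cite{Honda} proved that a Ricci limit space of Hausdorff dimension one is a one-dimensional Riemannian manifold, possibly with boundary. A tangent cone or asymptotic cone which is not a point is unbounded. Hence a cone of Hausdorff dimension one is a line or a ray, and the case $k=1$ applies.
\end{proof}

\begin{thebibliography}{CLL26}

\bibitem[Ale06]{Alexandrov} A. D. Alexandrov, \emph{Selected works. Part II: Intrinsic geometry of convex surfaces}, Chapman \& Hall/CRC, 2006.

\bibitem[Bor75]{Borell} C. Borell, \emph{Convex set functions in $d$-space}, Period. Math. Hungar. \textbf{6} (1975), 111--136.

\bibitem[BBI01]{BBI} D. Burago, Y. Burago and S. Ivanov, \emph{A course in metric geometry}, Graduate Studies in Mathematics 33, Amer. Math. Soc., 2001.

\bibitem[CLL26]{CLL} P.-Y. Chan, M.-C. Lee and M. Li, \emph{Volume growth and integral curvature bound for non-negatively curved three-manifolds}, arXiv:2609.24096.

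\bibitem[CC96]{CC-Ann} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996), 189--237.

\bibitem[CC97]{CC} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997), 406--480.

\bibitem[CN13]{CN} T. H. Colding and A. Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct. Anal. \textbf{23} (2013), 134--148.

\bibitem[Dem12]{Demailly} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[Hon13]{Honda} S. Honda, \emph{On low-dimensional Ricci limit spaces}, Nagoya Math. J. \textbf{209} (2013), 1--22.

\bibitem[Liu13]{Liu} G. Liu, \emph{$3$-manifolds with nonnegative Ricci curvature}, Invent. Math. \textbf{193} (2013), 367--375.

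\bibitem[LV09]{LV} J. Lott and C. Villani, \emph{Ricci curvature for metric-measure spaces via optimal transport}, Ann. of Math. \textbf{169} (2009), 903--991.

\bibitem[Men00]{Menguy} X. Menguy, \emph{Examples of nonpolar limit spaces}, Amer. J. Math. \textbf{122} (2000), 927--937.

\bibitem[PW22]{PW} J. Pan and G. Wei, \emph{Examples of Ricci limit spaces with non-integer Hausdorff dimension}, Geom. Funct. Anal. \textbf{32} (2022), 676--685.

\bibitem[Per97]{Perelman} G. Perelman, \emph{A complete Riemannian manifold of positive Ricci curvature with Euclidean volume growth and nonunique asymptotic cone}, in Comparison geometry, MSRI Publ. 30, Cambridge Univ. Press, 1997, 165--166.

\bibitem[Pog73]{Pogorelov} A. V. Pogorelov, \emph{Extrinsic geometry of convex surfaces}, Translations of Mathematical Monographs 35, Amer. Math. Soc., 1973.

\bibitem[SY82]{SY} R. Schoen and S.-T. Yau, \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, in Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982, 209--228.

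\bibitem[Stu06]{Sturm} K.-T. Sturm, \emph{On the geometry of metric measure spaces. II}, Acta Math. \textbf{196} (2006), 133--177.

\end{thebibliography}

\end{document}
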